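# A Square-Root Threshold for Approximate Equilibria in Polymatrix Coordination Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polymatrix coordination games always have pure Nash equilibria, but finding one is PLS-complete. We determine how well these equilibria can be approximated. For every fixed bound $\Delta$ on the degree of the graph, we compute an $O(\sqrt\Delta)$-approximate pure Nash equilibrium in polynomial time. This is optimal up to a constant factor, unless Unique End of Potential Line can be solved in randomized subexponential time. The same threshold holds for deviations by coalitions of any fixed size. For arbitrary games with $n$ players we obtain the factor $O(\sqrt{n\log n})$, and we rule out every constant factor unless Unique End of Potential Line can be solved in randomized quasi-polynomial time. Finally, we show that the threshold for strong equilibria is $\Theta(\Delta)$, and that a constant factor is attainable in weighted graph coordination games.

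## 1 Introduction

A *polymatrix coordination game with individual preferences* is played on an undirected graph $G=(N,E)$ whose $n$ nodes are the players. Player $i$ picks a strategy $s_i$ from a finite set $S_i$ and earns
$$p_i(s)=q^i(s_i)+\sum_{j:\{i,j\}\in E}q^{ij}(s_i,s_j).$$
All terms are non-negative, and the term of an edge is paid to both of its endpoints. In the special case of *graph coordination games*, the strategies are colors and an edge pays its weight exactly when its endpoints have the same color.

Rahn and Schäfer [16] studied the *$(\alpha,k)$-equilibria* of these games. These are the joint strategies from which no coalition of at most $k$ players can deviate so that every member gains more than a factor $\alpha$. They proved existence for $\alpha\ge2$ and gave nearly tight bounds on the price of anarchy. They also pointed out an obstacle to computing such equilibria. Exact Nash equilibria are PLS-complete [6], and the known technique for approximate ones [7] needs all Nash equilibria to have comparable potential. This property fails already in graph coordination games.

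A greedy algorithm achieves $\alpha=\Delta+1$, where $\Delta$ is the maximum degree. We know of no better guarantee for general games, and of no earlier hardness result for any constant $\alpha>1$. In this paper we ask which factors can be achieved efficiently.

**Our contributions.** The results are summarized in Table 1.

1. *Computation:* For all fixed $k$ and $\Delta$, we compute an $(O(\sqrt\Delta),k)$-equilibrium in polynomial time. If $\Delta$ is part of the input, we obtain the factor $O(\sqrt{\Delta\log\Delta})$. With at most $m$ strategies per player we also obtain $O(m)$.

2. *Hardness:* If Unique End of Potential Line (UEOPL) has no randomized subexponential algorithms, then $\Omega(\sqrt\Delta)$ is necessary for every large fixed $\Delta$, even for $k=1$. If UEOPL merely has no randomized quasi-polynomial algorithm, then the factors $\Delta^{1/2-\varepsilon}$ and $2^{\log^{1-\varepsilon}n}$ are out of reach.

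3. *Strong equilibria:* For $k=n$ the threshold is $\Theta(\Delta)$, which follows quickly from known results. For graph coordination games with arbitrary weights, color sets and preferences, we compute an $O(1)$-approximate strong equilibrium.

| Games | Coalition size | Algorithm | Conditional lower bound |
|---|---|---|---|
| fixed degree $\Delta$ | fixed $k$ | $O(\sqrt\Delta)$ | $\Omega(\sqrt\Delta)$ |
| arbitrary | fixed $k$ | $O(\sqrt{\Delta\log\Delta})$ | $\Delta^{1/2-\varepsilon}$ |
| fixed degree $\Delta$ | $n$ | $\Delta+1$ | $\Omega(\Delta)$ |
| graph coordination | $n$ | $O(1)$ | |

*Table 1. Approximation factors attainable in polynomial time.*

Our reductions from UEOPL take superpolynomial time, and we do not prove PLS-hardness. The bounds match as functions of $\Delta$. As functions of $n$ alone, a gap remains.

**Related work.** Bhalgat, Chakraborty and Khanna [5] and Caragiannis, Fanelli and Gravin [7] compute $(3+\varepsilon)$-approximate Nash equilibria in cut and party affiliation games. Caragiannis and Jiang [9] obtain a factor below 3 for cut games. Anshelevich and Sekar [2] compute approximate equilibria when all players choose from the same set of colors, and Apt et al. [3] treat unit edge weights. Mixed equilibria of polymatrix coordination games were recently shown to be CLS-complete [1].

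For general congestion games, Skopalik and Vöcking [18] prove PLS-hardness for every approximation factor. That result concerns costs. Turning costs into non-negative payoffs requires adding large constants, which destroys multiplicative guarantees.

Maximizing social welfare in our games contains Max 2-CSP, for which Lee and Manurangsi [14] prove $\Omega(\Delta)$-hardness. Approximate Nash equilibria are therefore quadratically easier than approximate welfare.

UEOPL was introduced by Fearnley et al. [11] and lies in PPAD ∩ PLS. Our reduction uses only that it describes a line whose points can be verified, can be advanced, and are unique. The cryptographically hard PPAD instances of [10, 13], including the subexponentially hard ones, are built from lines of this kind.

**Our techniques.** Our algorithm works in phases and freezes players of high payoff, following [5, 7, 8]. We replace the missing bound on the potential by learning. Whenever a phase gains too much potential, we store the current joint strategy in a *library* and restart. Later runs may move a coalition to its strategies in any stored profile. An argument in the style of the Johnson bound shows that only polynomially many restarts occur once the factor is of order $\sqrt\Delta$.

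The lower bound uses gates of decreasing weight, as in [17, 18], and a binary search along the line, as in [11]. The difficulty is to pass information from light players to heavy players who ignore gains below a factor $\alpha$. We do this with layers of increasing weight, which pay well only if they hold the encoding of one particular point. The encoding is an algebraic proof in the tradition of [4], sparsified as in [14]. Each player needs $O(\alpha)$ active neighbors, and each neighbor needs $O(\alpha)$ copies to exclude the other points of the line. This gives degree $O(\alpha^2)$.

## 2 Preliminaries

Payoffs are non-negative integers written in binary, and $|\mathcal G|$ is the encoding length of the game $\mathcal G$. All degrees are at most $\Delta$, where $2\le\Delta\le n$, and $m=\max_i|S_i|$. Logarithms have base 2. For a vector $z$ and an index set $K$, we write $z(K)=\sum_{i\in K}z_i$. The set of edges inside $K$ is $E[K]$.

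A *move* from a joint strategy $s$ is a pair $(K,s')$ such that $s'$ agrees with $s$ outside $K$. Members of $K$ may keep their strategies. We call $s$ an *$(\alpha,k)$-equilibrium* if no move with $1\le|K|\le k$ satisfies $p_i(s')>\alpha p_i(s)$ for all $i\in K$. The cases $k=1$ and $k=n$ are the $\alpha$-approximate *Nash* and *strong* equilibria.

Let $\mathrm{SW}_K(s)=\sum_{i\in K}p_i(s)$ and
$$\Phi_K(s)=\sum_{i\in K}q^i(s)+\sum_{e\in E:\,e\cap K\ne\emptyset}q^e(s),\qquad \Phi=\Phi_N.$$
For every move $(K,s')$ from $s$ we have
$$\Phi_K(s)\le \mathrm{SW}_K(s)\le2\Phi_K(s),\qquad \Phi(s')-\Phi(s)=\Phi_K(s')-\Phi_K(s).\tag{1}$$

Consider consecutive moves $(K_1,s^1),\dots,(K_r,s^r)$ starting from $s^0$, and let $K_j'=K_j\setminus(K_1\cup\dots\cup K_{j-1})$. A payoff term keeps its value until one of its players first takes part in a move. Hence
$$\Phi_{K_1\cup\dots\cup K_r}(s^0)\le\sum_{j}\Phi_{K_j'}(s^{j-1}).\tag{2}$$

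The proof of Lemma 4 is in the appendix. All other proofs are in the main text.

## 3 Computation

**Theorem 1.** *For every fixed $k$, an $(\alpha,k)$-equilibrium of a polymatrix coordination game with individual preferences can be computed in deterministic polynomial time with*

1. *$\alpha=O(\sqrt{\Delta\log\Delta})$;*
2. *$\alpha=O(\sqrt\Delta)$, if $\Delta$ is fixed;*
3. *$\alpha=O(m)$.*

*The constants in these factors are absolute.*

We give each player a *price* $\pi_i\in(0,\infty]$ and call a move $(K,s')$ *profitable* if $\Phi_K(s')>\pi(K)$. We also keep a set $\mathcal L$ of joint strategies, the *library*. Two tests search for a profitable move from $s$.

- *Star test.* Is there a move $(K,s')$ and a set $Z\subseteq K$ with $|Z|\le k$ such that $\Phi_Z(s')>\pi(K)$?
- *Library test.* Are there $\sigma\in\mathcal L$ and $K\subseteq N$ with $\sum_{e\in E[K]}q^e(\sigma)>\pi(K)$? If so, moving $K$ to $\sigma_K$ is profitable.

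Both tests take polynomial time. For the first, enumerate $Z$ and $s'_Z$. The contribution of each remaining player can then be optimized separately. The second test is a minimum cut computation for each $\sigma$.

The pair $(s,\pi)$ is *stable* if both tests fail. A *$\rho$-counterexample* to a stable pair is a move $(K,\sigma)$ from $s$ with $\Phi_K(\sigma)>\rho\,\pi(K)$.

**Lemma 1.** *Let $(K,\sigma)$ be a $\rho$-counterexample. For $e=\{i,j\}\in E[K]$, put $w_e=\min\{q^e(\sigma),\pi_i,\pi_j\}$. Then $w(E[K])>(\rho-1)\pi(K)$.*

*Proof.* Fix $i\in K$. Move $i$ to $\sigma_i$, and move every neighbor $j\in K$ with $q^{ij}(\sigma)>\pi_j$ to $\sigma_j$. The star test fails for $Z=\{i\}$, so
$$q^i(\sigma)+\sum_{j\notin K}q^{ij}(\sigma)+\sum_{j\in K}\big(q^{ij}(\sigma)-\pi_j\big)^+\le\pi_i,$$
where $j$ ranges over the neighbors of $i$. Sum over $i\in K$ and use $q^e\le w_e+(q^e-\pi_i)^++(q^e-\pi_j)^+$. This gives $\Phi_K(\sigma)\le\pi(K)+w(E[K])$. ∎

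The next lemma says that a library which stores every counterexample is rarely surprised, however the prices change.

**Lemma 2.** *For $t=1,\dots,T$, let $(s^t,\pi^t)$ be stable for a library containing $\sigma^1,\dots,\sigma^{t-1}$, and let $(K_t,\sigma^t)$ be a $\rho$-counterexample to it. Suppose that all finite prices lie in $[2^{-b},2^b]$, where $b\ge1$, and let $L=\lceil3\log\Delta\rceil$.*

1. *If $\rho\ge2+2\sqrt{8\Delta L}$, then $T\le b\,n^{O(1)}$.*
2. *If $\rho\ge2+4\sqrt\Delta$, then $T\le b\,n^{O(\Delta^6)}$.*

*Proof.* Put $\lambda=(\rho-2)/2$. We first simplify each counterexample, starting from the weights of Lemma 1.

Discard the edges with $w_{ij}<\max\{\pi_i,\pi_j\}/\Delta$. Charging each to its more expensive endpoint shows that their total weight is at most $\pi(K)$. The endpoints of each remaining edge have prices within a factor $\Delta$ of each other. So the edge lies inside one of the sets
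$$V_a=\{i\in K:\Delta^a\le\pi_i<\Delta^{a+2}\},\qquad a\in\mathbb Z.$$
Each player lies in two of these sets. Hence some $V_a$ spans weight more than $\lambda\pi(V_a)$. From this set, repeatedly remove a player $i$ of weighted degree below $\lambda\pi_i$. The weight remains larger than $\lambda$ times the total price, so a non-empty subgraph survives.

There are $O(b)$ possible values of $a$. It suffices to bound the number of rounds with the same $a$, which we again call $T$. Divide all weights and prices by $\Delta^a$. Let $w^t\in\mathbb R^E$ and $u^t\in\mathbb R^N$ be the surviving weights and prices of round $t$, extended by zeros. Let $J$ be the node-edge incidence matrix of $G$. Then
$$w^t_e\in\{0\}\cup[1/\Delta,\Delta^2),\qquad w^t_{ij}\le\min\{u^t_i,u^t_j\},\qquad \lambda u^t\le Jw^t,\qquad w^t(E)\ge1.$$
Also, $\|Jx\|^2\le2\Delta\|x\|^2$ for every $x$, in the Euclidean norm.

For $r<t$ and $\theta\ge0$, let $X_\theta=\{i:u^r_i>\theta,\ u^t_i>0\}$. The library test for $\sigma^r$ fails in round $t$, so $w^r(E[X_\theta])\le u^t(X_\theta)$. Integrating over $\theta$ gives
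$$\sum_{e:\,w^t_e>0}(w^r_e)^2\le\langle u^r,u^t\rangle\le\lambda^{-2}\langle Jw^r,Jw^t\rangle.\tag{3}$$

*Claim 1.* Let $W=\sum_tw^t$ and sum (3) over all $r<t$. The right-hand side is at most $\Delta\lambda^{-2}\|W\|^2\le\|W\|^2/(8L)$. On the left, split the positive weights of each edge into $L$ dyadic classes. Within a class, $(w_e^r)^2\ge w^r_ew^t_e/2$. By Cauchy–Schwarz over the classes, the left-hand side is at least
$$\frac{\|W\|^2}{4L}-\frac14\sum_t\|w^t\|^2.$$
Thus $\|W\|^2\le2LT|E|\Delta^4$. Since $\|W\|^2\ge T^2/|E|$, we obtain $T\le2L|E|^2\Delta^4$.

*Claim 2.* Let $\chi^t$ be the indicator vector of the support of $w^t$, and let $x^t=(w^t,\chi^t)$. Take an interval of rounds of even length. Let $\bar x$ be the mean of $x^t$ over the interval, and let $\bar x_1=(\bar w_1,\bar\chi_1)$ and $\bar x_2=(\bar w_2,\bar\chi_2)$ be the means over its first and second half. Put $\xi=\|\bar x_1-\bar x_2\|$.

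Let $z_e$ be the mean of $(w_e^r)^2$ over the first half. Then $z_e\bar\chi_{1,e}\ge\bar w_{1,e}^2$ by Cauchy–Schwarz, and $z_e\le\Delta^2\bar w_{1,e}$. Average (3) over $r$ in the first half and $t$ in the second. Since $\lambda^2\ge4\Delta$,
$$\|\bar w_1\|^2-\Delta^2\|\bar w_1\|\xi\le\langle z,\bar\chi_2\rangle\le\tfrac12\|\bar w_1\|\|\bar w_2\|\le\tfrac12\|\bar w_1\|\big(\|\bar w_1\|+\xi\big).$$
So $\|\bar w_1\|\le3\Delta^2\xi$. Together with $\chi^t\le\Delta w^t$, this gives $\|\bar x\|\le7\Delta^3\xi$. The parallelogram law now yields
$$\max\{\|\bar x_1\|^2,\|\bar x_2\|^2\}\ge\|\bar x\|^2+\frac{\xi^2}4\ge\Big(1+\frac1{196\Delta^6}\Big)\|\bar x\|^2.$$
Starting from the first $2^{\lfloor\log T\rfloor}$ rounds, we can pass to the half with the larger norm $\lfloor\log T\rfloor$ times. Every mean has squared norm between $1/|E|$ and $2|E|\Delta^4$. Hence $\log T=O(\Delta^6\log n)$. ∎

We now describe one *run* of the algorithm, for a given integer $\rho\ge1$ and a given library. Let $U$ be one plus the sum of all payoff entries, and put
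$$\beta=16\rho,\qquad R=192\rho n,\qquad\theta_h=U/R^h.$$
Start from any joint strategy, with no player frozen. For $h=0,1,\dots$, up to and including the first $h$ with $\theta_h<1$, execute the following phase.

1. At the current joint strategy $s$, set
$$\pi_i=\begin{cases}\infty&\text{if $i$ is frozen,}\\ 2(p_i(s)+\theta_{h+1})&\text{if $i$ is not frozen and }p_i(s)\le\theta_h,\\ \beta p_i(s)&\text{otherwise.}\end{cases}$$
2. While a test succeeds, make the move it finds and update the prices. If $h\ge1$, perform the following check after every move. Let $M$ be the set of players who have taken part in a move of this phase. If $\Phi_M(s)>\rho\,\pi^{h-1}(M)$, *abort* and report $s$.
3. Call the resulting stable pair $(s^h,\pi^h)$. Then freeze all players with $p_i(s^h)>\theta_h$.

In an aborted run, $(M,s)$ is a $\rho$-counterexample to $(s^{h-1},\pi^{h-1})$.

**Lemma 3.** *A run takes time polynomial in $|\mathcal G|$, $|\mathcal L|$ and $\rho$. If it is not aborted, it ends in a $(64\rho,k)$-equilibrium. If no stable pair has a $\rho$-counterexample, it ends in a $64\rho^2$-approximate strong equilibrium.*

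*Proof.* We always have $\pi_i\ge2p_i(s)$. By (1), a profitable move of $K$ in phase $h$ increases $\Phi$ by more than $\pi(K)/2\ge\theta_{h+1}$. So phase 0 has at most $R$ moves.

Let $h\ge1$ and consider a moment at which the check has just been passed. The prices of all moves of this phase sum to at most $2(\Phi(s)-\Phi(s^{h-1}))\le2\Phi_M(s)$. When a player first joins $M$, his payoff is either at most $\theta_h$ or equal to $\pi_i/\beta$. By (1) and (2),
$$\Phi_M(s^{h-1})\le n\theta_h+\frac2\beta\Phi_M(s).$$
The members of $M$ were not frozen after phase $h-1$, so $\pi^{h-1}(M)\le4\Phi_M(s^{h-1})+2n\theta_h$. Passing the check therefore implies $\Phi_M(s)\le6\rho n\theta_h+\Phi_M(s)/2$. Hence
$$\Phi_M(s^{h-1})\le\Phi_M(s)\le12\rho n\theta_h.\tag{4}$$
The phase thus has at most $12\rho nR+1$ moves. There are $O(1+\log U)$ phases, which proves the time bound.

Let $s^*$ be the final joint strategy, and let $(Z,s')$ be any move from $s^*$ with $Z\neq\emptyset$. Suppose first that some member of $Z$ gets frozen. Let $h$ be the first phase at whose end this happens, so that $\mathrm{SW}_Z(s^h)>\theta_h$. Let $M$ now consist of all players who take part in a move after phase $h$. View each later phase as a single move. By (2) and (4),
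$$\Phi_M(s^h)\le\sum_{h'>h}12\rho n\theta_{h'}\le\theta_h/8.$$
It follows that
$$\mathrm{SW}_Z(s^*)\ge\mathrm{SW}_Z(s^h)-2\Phi_M(s^h)\ge\tfrac34\mathrm{SW}_Z(s^h).$$
No player in $Z\cup M$ was frozen during phase $h$. Therefore
$$\pi^h(Z\cup M)\le\beta\big(\mathrm{SW}_Z(s^h)+\theta_h/4\big)+2n\theta_{h+1}\le\tfrac32\beta\,\mathrm{SW}_Z(s^h)\le2\beta\,\mathrm{SW}_Z(s^*).$$

Now $(Z\cup M,s')$ is a move from $s^h$. If $|Z|\le k$, the failure of the star test gives $\Phi_Z(s')\le\pi^h(Z\cup M)$. So $\mathrm{SW}_Z(s')\le64\rho\,\mathrm{SW}_Z(s^*)$, and some member of $Z$ gains at most a factor $64\rho$. If there are no counterexamples, then $\Phi_Z(s')\le\rho\,\pi^h(Z\cup M)$ for $Z$ of any size, which gives the factor $64\rho^2$.

Suppose instead that no member of $Z$ is ever frozen. Then all members have final payoff 0, and the final prices satisfy $\rho\,\pi(Z)<1$. The same two arguments give $\Phi_Z(s')<1$, so nobody in $Z$ gains. ∎

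*Proof (Theorem 1).* For the first two claims, take the smallest integer $\rho$ allowed by the corresponding claim of Lemma 2, and start with an empty library. Whenever a run is aborted, add the reported joint strategy to the library and start a new run. All prices have polynomial bit length, so Lemma 2 bounds the number of runs. Lemma 3 applies to the last run.

For the third claim, choose a prime $m'\in[m,2m]$. List the strategies of each player in $m'$ slots, with repetitions if necessary. Let $\mathcal L$ be a polynomial-size sample space in which the players choose uniform and pairwise independent slots. Put $\rho=m'+1$.

Suppose that $(K,\sigma)$ is a $\rho$-counterexample. Mark one slot containing $\sigma_i$ for each $i\in K$, and let $K'\subseteq K$ be the random set of players who choose their marked slot. By Lemma 1,
$$\mathbb E\big[w(E[K'])-\pi(K')\big]=\frac{w(E[K])}{m'^2}-\frac{\pi(K)}{m'}>0.$$
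So the library test succeeds, contradicting stability. Hence a single run suffices. ∎

## 4 Hardness

An instance of UEOPL [11] consists of circuits $\mathrm{succ}$ and $\mathrm{pred}$, which map bit strings (*points*) to points, and a circuit $\mathrm{pot}$ with values in $\{0,\dots,2^\ell-1\}$. They satisfy $\mathrm{pred}(0)=0\ne\mathrm{succ}(0)$ and $\mathrm{pot}(0)=0$. The solutions are:

- a point $x$ with $\mathrm{pred}(\mathrm{succ}(x))\ne x$, or with $\mathrm{succ}(\mathrm{pred}(x))\ne x\ne0$;
- a point $x\ne\mathrm{succ}(x)$ with $\mathrm{pot}(\mathrm{succ}(x))\le\mathrm{pot}(x)$;
- two distinct points $x,y$, neither fixed by $\mathrm{succ}$, with $\mathrm{pot}(x)=\mathrm{pot}(y)$ or $\mathrm{pot}(x)<\mathrm{pot}(y)<\mathrm{pot}(\mathrm{succ}(x))$.

We call the pair $(t,x)$ *valid* if $\mathrm{pot}(x)\le t<\mathrm{pot}(\mathrm{succ}(x))$, and we call $t$ its *time*. We measure an instance by a number $\nu$, polynomial in its length, that exceeds both this length and the total number of inputs and gates of a NAND circuit for validity.

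**Theorem 2.** *The following holds for approximate Nash equilibria, even without individual preferences.*

1. *Suppose that for some $\varepsilon>0$, UEOPL has no randomized algorithm with running time $2^{O(\nu^\varepsilon)}$. Then there is a $c>0$ such that, for every sufficiently large fixed $\Delta$, no polynomial-time algorithm achieves the factor $c\sqrt\Delta$ in games of degree at most $\Delta$.*
2. *Suppose that UEOPL has no randomized quasi-polynomial algorithm. Then for every $\varepsilon\in(0,1/2)$, no polynomial-time algorithm achieves the factor $\Delta^{1/2-\varepsilon}$ in all games, and none achieves $2^{\log^{1-\varepsilon}|\mathcal G|}$. In particular, none achieves a constant factor.*

Every $(\alpha,k)$-equilibrium is an $\alpha$-approximate Nash equilibrium, so the theorem applies to every $k$. Both claims follow from one reduction.

**Theorem 3.** *Let $r\ge2$ and $\alpha\ge1$ be integers, and put*
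$$b=\lceil\nu^{1/(r-1)}\rceil,\qquad\Gamma=(r\alpha)^{rb^2+r^{11}}.$$
*From a UEOPL instance one can construct, in randomized time $\Gamma^{O(1)}$, a polymatrix coordination game of degree $O(r^{22}\alpha^2)$ with the following property. With probability at least $1/2$, every $\alpha$-approximate Nash equilibrium of the game yields a solution of the instance in time $\Gamma^{O(1)}$.*

*Proof (Theorem 2).* For the first claim, fix $r$ with $2/(r-1)\le\varepsilon$. Given $\Delta$, take the largest $\alpha$ for which the degree bound of Theorem 3 is at most $\Delta$. Then $\alpha\ge c\sqrt\Delta$, where $c$ depends only on $r$, and $\Gamma^{O(1)}=2^{O(\nu^\varepsilon)}$.

For the second claim, take $r=\lceil\log\nu\rceil+1$ and $\alpha=2^{\lceil\log^a\nu\rceil}$, for a constant $a$ with $(a+11)(1-\varepsilon)<a$. Then $b=2$, $\log\Gamma=O(\log^{a+11}\nu)$ and $\Delta\le\alpha^{2+o(1)}$. For large $\nu$, both factors are at most $\alpha$. ∎

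The reduction uses the following gadget. A *labeling* assigns labels to some, not necessarily all, of its nodes.

**Lemma 4.** *There is an absolute integer constant $c_1$ such that, with $C=c_1r^{11}$ and $d=320C\alpha$, the following can be constructed in randomized time $\Gamma^{O(1)}$:*

- *a directed multigraph on a set $V$, with in-degrees at most $d$ and out-degrees at most $100d$;*
- *a label set $\Sigma_v$ for each node, in which every label carries a tag from $\{1,\dots,600d\}$;*
- *for each arc, a constraint on the labels of its tail and its head;*
- *algorithms with running time $\Gamma^{O(1)}$ that compute a tag $h_v(t)$ for each $0\le t<2^\ell$, a label $c_v(t,x)$ with tag $h_v(t)$ for each valid pair, and a list $\mathrm{Dec}(A)$ of valid pairs for each labeling $A$.*

*With probability at least $1/2$, they have the following properties.*

**(G1)** *The labeling $c(t,x)$ satisfies every arc. If $A$ agrees with it on at least 90% of $V$, then $(t,x)\in\mathrm{Dec}(A)$.*

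**(G2)** *If $X$ contains at least 90% of $V$, then at least 95% of the nodes have at least $d/2$ incoming arcs from $X$.*

**(G3)** *Let $(t,x)$ be valid, and let $A,A'$ be labelings that use only the tag $h_v(t)$ at each node $v$. Suppose that $\mathrm{Dec}(A)\cup\mathrm{Dec}(A')$ contains no pair $(t,x')$ with $x'\ne x$. Then, among the arcs $(v,v')$ satisfied by $(A_v,A'_{v'})$, all but at most $C|V|$ have $A_v=c_v(t,x)$ and $A'_{v'}=c_{v'}(t,x)$.*

*Proof (Theorem 3).* We use three facts about valid pairs.

- Two valid pairs with the same time and different points give a solution.
- The pair $(0,0)$ is valid unless $0$ is a solution. We assume that it is valid.
- If $(t,x)$ is valid, then $(t+1,x)$ or $(t+1,\mathrm{succ}(x))$ is valid, or one of $x$ and $\mathrm{succ}(x)$ is a solution.

To see the last fact, let $y=\mathrm{succ}(x)$. If neither pair is valid, then $\mathrm{pot}(\mathrm{succ}(y))\le\mathrm{pot}(y)=t+1$. So $y$ is a solution unless $\mathrm{succ}(y)=y$. In that case $\mathrm{pred}(y)$ differs from $x$ or from $y$, and that point is a solution.

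*Gates.* A *gate of weight $w$* is a player $g$ with two input players $i$ and $j$, a partial map $\varphi:S_i\to S_g$ and a total map $\psi:S_j\to S_g$. The edge $\{i,g\}$ pays $2\alpha w$ if $s_g=\varphi(s_i)$, and the edge $\{j,g\}$ pays $w$ if $s_g=\psi(s_j)$. Here and below, unspecified payoffs are zero and parallel edges are added up. The gate is *correct* if it plays $\varphi(s_i)$ when this is defined, and $\psi(s_j)$ otherwise.

Suppose that the other edges at $g$ can pay less than $w/\alpha$ in total. Then $g$ is correct in every $\alpha$-approximate Nash equilibrium. Indeed, if $\varphi(s_i)$ is defined, a wrong strategy earns less than $2w$ and the correct one earns at least $2\alpha w$. Otherwise, a wrong strategy earns less than $w/\alpha$ and the correct one earns at least $w$.

Gates can compute any function of one input, by omitting $i$. They can compute constants, by using an input player with a single strategy, and they can compute NOR. They can also play a prescribed strategy if the first input is 1, and copy the second input otherwise. A chain of gates of the last kind turns indicator bits into a label. So gates simulate Boolean circuits whose inputs and outputs are labels, with overhead polynomial in the size of the label sets. Using copy gates, we let every gate feed at most two gates, every input of a circuit feed one gate, and every output feed no gate of its own circuit.

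*Amplifiers.* Let $\Delta=60600d^2+2$, and let $B$ be the least power of two with $B\ge8\alpha^2\Delta$. For a depth bound $H$ fixed below, put
$$W_j=B^{(\ell+1-j)(H+3)},\qquad j=0,\dots,\ell.$$
For $j=1,\dots,\ell$, *amplifier $j$* has layers $0,\dots,\log W_j$.

- Layer 0 has one gate for each $v\in V$, with strategy set $\Sigma_v\cup\{\bot\}$.
- Every other layer has one player for each node $v$ and each tag. His strategies are $\bot$ and the labels in $\Sigma_v$ with that tag.
- For each arc $(v,v')$, every player of $v$ in layer $i-1$ is joined to every player of $v'$ in layer $i$. The edge pays $2^i$ if both play labels and these satisfy the arc.
- Each player outside layer 0 is joined to a binary gate of his own, his *switch*. This edge pays $BW_j$ if the switch plays 1 and the player plays $\bot$. The player is *active* if his switch plays 0.

*Circuits.* Circuits $\mathcal C_0,\dots,\mathcal C_\ell$ compute valid pairs $(t_j,x_j)$. Circuit $\mathcal C_0$ outputs $(t_0,x_0)=(0,0)$. For $j\ge1$, let $\tau_j=t_{j-1}+2^{\ell-j}$.

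Circuit $\mathcal C_{j-1}$ also outputs the switches of amplifier $j$. In every positive layer, it activates exactly the player of $v$ with tag $h_v(\tau_j)$. The active players of a layer thus define a labeling, where $\bot$ means no label.

Circuit $\mathcal C_j$ reads $(t_{j-1},x_{j-1})$ and the top layer of amplifier $j$, and applies $\mathrm{Dec}$ to the labeling of that layer. If the list contains a pair with time $\tau_j$, the first such pair becomes $(t_j,x_j)$. Otherwise $(t_j,x_j)=(t_{j-1},x_{j-1})$.

Finally, $\mathcal C_\ell$ looks for $y\in\{x_\ell,\mathrm{succ}(x_\ell)\}$ such that $(t_\ell+1,y)$ is valid. It outputs $c(t_\ell+1,y)$ as layer 0 of every amplifier. If there is no such $y$, it outputs $\bot$ everywhere.

Apart from copying the switch bits to all layers, each circuit has size at most some $H_0=\Gamma^{O(1)}$ that does not depend on $H$. Copying along binary trees adds depth $O(\log\log W_0)=O(\log(\ell H\log B))$. So we can choose $H=\Gamma^{O(1)}$ to bound all depths. A gate at depth $i\in\{1,\dots,H\}$ of $\mathcal C_j$ gets weight $W_j/B^i$. The resulting game has size $\Gamma^{O(1)}$ and degree at most $\Delta=O(r^{22}\alpha^2)$, even counting parallel edges.

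*Analysis.* Assume (G1)–(G3) and fix an $\alpha$-approximate Nash equilibrium. All gates are correct, for the following reasons.

- A gate of weight $w$ that feeds other gates gets at most $4\alpha w/B<w/\alpha$ from them.
- A switch of amplifier $j$ has weight at least $B^3W_j$, and its other edge pays at most $BW_j$.
- A gate of layer 0 has weight at least $B^3$, and its other edges pay at most $2\Delta$.

An inactive player of amplifier $j$ earns at least $BW_j$ from $\bot$ and at most $\Delta W_j$ from a label. So he plays $\bot$.

If $\mathcal C_\ell$ finds no $y$, we have a solution. Assume that it finds one. Validity implies $t_\ell<2^\ell-1$, so some circuit $\mathcal C_j$ kept the previous pair. For the largest such $j$ we have $\tau_j=t_\ell+1$.

Apply $\mathrm{Dec}$ to every layer of amplifier $j$. We claim that some list contains a pair $(\tau_j,y')$ with $y'\ne y$. Together with $(\tau_j,y)$, this gives a solution.

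Suppose not. Then (G3) applies to every two consecutive layers. Call a node of a layer *good* if its label is $c_v(\tau_j,y)$. We show by induction that at least 90% of the nodes of each layer are good. All nodes of layer 0 are good.

Assume the statement for layer $i-1$. By (G1) and (G2), at least 95% of the active players of layer $i$ can earn at least $2^id/2$ by playing the good label. Suppose that such a player currently has $z$ paying edges to the adjacent layers. His payoff is at most $(2z+1)2^i$, including the edge to $\mathcal C_j$ if he is in the top layer. The equilibrium condition gives $2z+1\ge d/(2\alpha)$, and hence $z\ge d/(8\alpha)$.

By (G3), the nodes of layer $i$ that are not good have at most $2C|V|$ paying edges to the adjacent layers in total. So at most $16C\alpha|V|/d=0.05|V|$ of the players above are not good. This completes the induction.

By (G1), the list of the top layer contains $(\tau_j,y)$. Then $\mathcal C_j$ would not have kept the previous pair, a contradiction. ∎

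## 5 Strong equilibria

The square-root improvement does not extend to coalitions of unbounded size. In graph coordination games, on the other hand, the dependence on the degree disappears.

**Theorem 4.**

1. *A $(\Delta+1)$-approximate strong equilibrium can be computed in polynomial time. For every sufficiently large fixed $\Delta$, the factor $\Delta/8$ cannot be achieved in polynomial time unless $\mathrm{NP}\subseteq\mathrm{BPP}$.*
2. *In graph coordination games with individual preferences, a $256$-approximate strong equilibrium can be computed in polynomial time.*

*Proof.* For the first claim, fix strategies greedily. Among all terms $q^i$ and $q^{ij}$ that involve an unfixed player, take one whose largest value, given the strategies fixed so far, is maximal. Fix its players so that this value is attained, and repeat. In any coalition, consider a member who was fixed first, say at value $z$. His payoff is at least $z$. After the deviation, each of his at most $\Delta+1$ terms is worth at most $z$.

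An $\alpha$-approximate strong equilibrium achieves a $1/(2\alpha)$ fraction of the optimal social welfare [16, Theorem 4]. For large fixed $\Delta$, Max 2-CSP of degree at most $\Delta$ has no polynomial-time $\Delta/4$-approximation unless $\mathrm{NP}\subseteq\mathrm{BPP}$ [14, Theorem 2]. This gives the lower bound.

For the second claim, let the library contain, for each color, a joint strategy in which every player who can choose that color does so. Suppose that $(K,\sigma)$ is a 2-counterexample. By Lemma 1, $w(E[K])>\pi(K)$. Every edge with $w_e>0$ has endpoints of the same color under $\sigma$, so some color class $K'\subseteq K$ satisfies $w(E[K'])>\pi(K')$. Then the library test succeeds, a contradiction. Now apply Lemma 3 with $\rho=2$ and $k=1$. ∎

## A Missing proofs of Section 4

We prove Lemma 4. Put $D=3r$ and $\delta=d^{-2}$. Let $\mathbb F$ be a prime field of size $F\in[d^{c_2},2d^{c_2}]$. We first choose a large absolute constant $c_2$, and then choose $c_1$ large in terms of $c_2$. Since $D\le d$, this makes $D/F$ smaller than each fixed power of $\delta$ needed below.

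Besides the Schwartz–Zippel lemma, we use three facts. In (F1) and (F2), $f$ is any function $\mathbb F^\mu\to\mathbb F$.

**(F1)** *Line-point test* [12]. There is an absolute constant $\kappa>0$ such that the following holds for every $\mu$ whenever $\delta>(D/F)^\kappa$. Assign a univariate polynomial of degree at most $D$ to each line. Suppose that, for a random line and a random point on it, the polynomial agrees with $f$ with probability at least $3\delta$. Then $f$ agrees with a polynomial of total degree at most $D$ on at least a $2\delta$ fraction of $\mathbb F^\mu$.

**(F2)** *List decoding* [15]. The polynomials of degree at most $D$ that agree with $f$ on at least a $2\sqrt{D/F}$ fraction of $\mathbb F^\mu$ can be listed in time $F^{O(\mu)}$.

**(F3)** A family of sets of density at least $\eta$, whose pairwise intersections have density below $\eta^2/5$, has at most $2/\eta$ members. This follows by applying inclusion–exclusion to $\lceil2/\eta\rceil$ members.

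### The encoding

Let $I=\{1,\dots,b\}^r$. Since $b^{r-1}\ge\nu$, we can represent a valid pair $(t,x)$ by a vector $a\in\mathbb F^I$ as follows. The positions $i$ with $i_1=1$ hold the bits of $t$. The other positions hold an entry $a_o=1$, the bits of $x$, and the gate values of the validity circuit. Unused positions hold zeros.

These vectors are exactly the solutions with $a_o=1$ of a system of homogeneous quadratic equations
$$\sum_{i,j\in I}T_{c,i,j}\,a_ia_j=0\qquad(c\in I).$$
We use $a_i^2=a_ia_o$ for input bits, $a_la_o=a_o^2-a_ia_j$ for NAND gates, $a_la_o=a_o^2$ for the output gate, and $a_ia_o=0$ for unused positions.

For an $r$-tuple $X$ of vectors in $\mathbb F^b$, write $X^i=\prod_lX_l[i_l]$. For an $r$-tuple $Z$ of $b\times b$ matrices, write $Z^{i',i}=\prod_lZ_l[i'_l,i_l]$. The vectors and matrices in these tuples are called *blocks*. The *encoding* of $(t,x)$ is $g(X;\zeta,Z,Z')=Q(X)+P(\zeta,Z,Z')$, where
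$$Q(X)=\sum_ia_iX^i,\qquad P(\zeta,Z,Z')=\sum_{c,i,j,i',j'}T_{c,i,j}\,a_{i'}a_{j'}\,\zeta^cZ^{i',i}Z'^{\,j',j}.$$
It has degree at most $D$ in $\mu=2rb+2rb^2$ variables.

For an arbitrary $g$ of degree at most $D$, put $Q=g(\cdot\,;0)$ and $P=g(0;\cdot)$. Consider the following identities.

1. If each of the $4r$ blocks is multiplied by its own scalar, the value of $g$ becomes $\lambda Q(X)+\lambda'P(\zeta,Z,Z')$. Here $\lambda$ is the product of the first $r$ scalars and $\lambda'$ is the product of the others.
2. $P(\zeta,X\otimes Y,X'\otimes Y')=Q(X)\,Q(X')\sum_{c,i,j}T_{c,i,j}\,\zeta^cY^iY'^{\,j}$, where $\otimes$ is the blockwise outer product.
3. $P(\zeta,\mathrm{Id},\mathrm{Id})=0$, where $\mathrm{Id}$ is the tuple of identity matrices.
4. $Q(e_{o_1},\dots,e_{o_r})=1$, where the $e_l$ are unit vectors.

Every encoding satisfies these identities. Conversely, the first implies that $g(0)=0$, that $g=Q+P$, and that $Q$ and $P$ are linear in each of their blocks. This defines the coefficients $a_i$ of $Q$. The second identity then determines all coefficients of $P$. The last two say that $a$ solves the system and that $a_o=1$. So the identities characterize the encodings.

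Let $\Omega$ be the set of assignments to the formal variables of these identities, so that $|\Omega|=F^{O(\mu)}$. Checking the identities at $\omega\in\Omega$ requires the values of $g$ at eight points $z_1(\omega),\dots,z_8(\omega)$. The identities have degree at most $3D$. Hence a polynomial of degree at most $D$ that passes the check for more than a $3D/F$ fraction of $\Omega$ is an encoding.

We add a ninth point $z_9(\omega)=(e_1,X_2,\dots,X_r;0)$. The value of an encoding at this point is a multilinear form $E_t(\omega)$ whose coefficients are the bits of $t$. This form is defined for every $0\le t<2^\ell$. For $t\ne t'$, the forms $E_t$ and $E_{t'}$ agree on at most a $D/F$ fraction of $\Omega$.

### The gadget

The set $V$ contains $(|\Omega|F^{2\mu})^3$ copies of each triple $(\omega,y,y')\in\Omega\times\mathbb F^\mu\times\mathbb F^\mu$. Thus each triple has $|V|^{3/4}$ copies. For a node $v$ with this triple, put $E_t(v)=E_t(\omega)$ and
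$$\phi_v(u)=\sum_{l=1}^9u_lz_l(\omega)+u_{10}y+u_{11}y',\qquad u\in\mathbb F^{11}.$$
The labels of $v$ are the polynomials of degree at most $D$ on $\mathbb F^{11}$ whose values at $e_1,\dots,e_8$ pass the check at $\omega$. There are at most $F^{(D+1)^{11}}$ of them. If $g$ encodes $(t,x)$, let $c_v(t,x)=g\circ\phi_v$.

Choose independent uniformly random functions $H_v:\mathbb F\to\{1,\dots,600d\}$. The tag of a label $A_v$ is $H_v(A_v(e_9))$, and $h_v(t)=H_v(E_t(v))$.

A *port* is a pair $(v,u)$ with $u_{11}\ne0$. It lies at the point $\phi_v(u)$. Varying $y'$ shows that all points have the same number of ports. For each node $v'$, we repeat the following $d$ times independently. Choose a uniform port $(v',u')$ of $v'$, and then a uniform port $(v,u)$ at the same point. Add the arc $(v,v')$, whose constraint is that the tail label at $u$ equals the head label at $u'$. For a uniformly random $v'$, the point and the two ports are each uniform, and the ports are independent given the point.

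At the end, delete all arcs leaving nodes of out-degree above $100d$. These nodes form at most 1% of $V$.

A polynomial $g$ of degree at most $D$ *matches* a labeling $A$ at $v$ if $A_v=g\circ\phi_v$. If $g$ matches at $\delta^2|V|$ or more nodes, then it passes the check for at least a $\delta^2$ fraction of $\Omega$, and so it is an encoding. Let $\mathrm{Dec}(A)$ consist of the valid pairs encoded by these polynomials. By (F3), it has at most $2/\delta^2$ members.

To compute $\mathrm{Dec}(A)$, fix $\omega$, $y$ and the number of the copy, and form the table $y'\mapsto A_v(e_{11})$. Fill in missing values arbitrarily. Each polynomial that we seek agrees with one of these tables on at least a $\delta^2$ fraction of the points, so (F2) finds it.

The construction and all algorithms take time $F^{O(\mu+D^{11})}=\Gamma^{O(1)}$. Property (G1) is immediate.

### Proof of (G2)

Consider the arcs before the deletion. Fix $Y\subseteq V$ of density at most $0.11$. Let $\psi(z)$ be the fraction of the ports at $z$ that belong to nodes of $Y$. An arc into $v'$ starts in $Y$ with probability $\mathbb E_{u'}\psi(\phi_{v'}(u'))$.

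Over a random $v'$, this quantity has mean at most $0.11$ and variance at most $1/F$. Indeed, two choices of $u'$ give independent points unless their last two coordinates are proportional, which has probability $1/F$. By Chebyshev's inequality, the quantity is at most $0.2$ for at least 99% of the nodes.

Each of these nodes independently receives more than $d/2$ arcs from $Y$ with probability at most $e^{-0.18d}$. The probability that this happens at $0.04|V|$ or more nodes, for some $Y$, is at most $4^{|V|}e^{-0.0072d|V|}<0.1$. To obtain (G2), let $Y$ consist of $V\setminus X$ and the nodes whose arcs were deleted.

### Proof of (G3)

*Claim 1.* Suppose that every polynomial of degree at most $D$ matches $A$ at fewer than $\delta^2|V|$ nodes. Then for every $f:\mathbb F^\mu\to\mathbb F$, a random port satisfies $A_v(u)=f(\phi_v(u))$ with probability at most $7\delta$.

*Proof.* First let $v\in V$ and $u\in\mathbb F^{11}$ be uniform. By (F3), at most $2/\delta$ polynomials of degree at most $D$ agree with $f$ on a $\delta$ fraction of the points or more. Let $Y$ be the set of points at which $f$ agrees with one of them. The probability that $A_v(u)=f(\phi_v(u))$ and $\phi_v(u)\in Y$ is at most $(2/\delta)(\delta^2+D/F)\le3\delta$.

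Obtain $f'$ from $f$ by choosing fresh uniform values on $Y$. A fixed polynomial of degree at most $D$ agrees with $f'$ at fewer than $\delta F^\mu$ points outside $Y$. By Hoeffding's inequality, it agrees at more than $\delta F^\mu$ points of $Y$ with probability at most $\exp(-\delta^2F^\mu/2)$. There are at most $F^{(D+1)^\mu}$ such polynomials. So we can fix $f'$ such that all of them agree with it on less than a $2\delta$ fraction. By (F1), every assignment of polynomials to lines passes the test against $f'$ with probability below $3\delta$. By averaging, the same holds for randomized assignments.

Choose uniform $v,u,u'$. Assign the polynomial $\lambda\mapsto A_v(u+\lambda u')$ to the line $\lambda\mapsto\phi_v(u)+\lambda\phi_v(u')$, using the zero polynomial if $v$ has no label. With probability at least $1-3/F$, the last two coordinates of $u$ and $u'$ form an invertible matrix and $\phi_v(u')\ne0$. Conditioned on this event, the line is uniform. For uniform $\lambda$, the vector $u+\lambda u'$ is uniform and independent of $v$. Hence $\Pr[A_v(u)=f'(\phi_v(u))]\le3\delta+3/F$.

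Since $f=f'$ outside $Y$, adding the two bounds gives $6\delta+3/F$. Conditioning on $u_{11}\ne0$ raises this to at most $7\delta$. ∎

For $t\ne t'$, let
$$U_{t,t'}=\{v:E_t(v)\ne E_{t'}(v)\text{ and }h_v(t)=h_v(t')\}.$$

*Claim 2.* With probability at least $0.9$, for all $t\ne t'$, every set $X\subseteq U_{t,t'}$ spans at most $2|X|$ arcs.

*Proof.* Let $z_0=\lceil2\ell+\log|V|\rceil+10$. The final graph has degree at most $101d$. Ignoring directions, it therefore has at most $|V|(101ed)^{z_0}$ connected sets of size $z_0$. The functions $H_v$ are independent of the graph, so each such set lies in $U_{t,t'}$ with probability at most $(600d)^{-z_0}$. Hence, except with probability $4^\ell|V|2^{-z_0}\le2^{-10}$, every component of every $U_{t,t'}$ has fewer than $z_0$ nodes.

The copy used as the tail of an arc is uniform. So a given arc has a given tail with probability at most $|V|^{-3/4}$. The probability that some set of $z\le z_0$ nodes spans $2z$ or more arcs is thus at most
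$$\sum_{z=1}^{z_0}|V|^z\big(z^2d\,|V|^{-3/4}\big)^{2z}=\sum_{z=1}^{z_0}\big(z^4d^2|V|^{-1/2}\big)^z<0.05.$$
Here we used $|V|\ge F^{8\mu}$ and $\ell\le b^r\le2^\mu$. The claim follows by summing over the components of $X$. ∎

Fix a time $t$ and any two labelings $A,A'$, for now without regard to tags. Let $\mathcal P$ be the set of encodings of the pairs in $\mathrm{Dec}(A)\cup\mathrm{Dec}(A')$. It has at most $4/\delta^2$ members, and it does not depend on the arcs. Call a satisfied arc $(v,v')$ *regular of type $g$* if both of the following hold:

- $g$ is the unique member of $\mathcal P$ matching $A$ at $v$, and the unique member matching $A'$ at $v'$;
- if the time $t'$ of $g$ differs from $t$, then $E_t\ne E_{t'}$ at both $v$ and $v'$.

We bound the probability that an arc into a random node is satisfied but not regular.

Restrict $A$ to the nodes at which no member of $\mathcal P$ matches. This restriction satisfies the hypothesis of Claim 1. Apply the claim to the random function $f$ that evaluates $A'$ at a random port of each point, taking the value 0 if there is no label. It shows that the arc is satisfied and its tail is unmatched with probability at most $7\delta$. The same bound holds for the head.

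If both ends of a satisfied arc are matched, it can fail to be regular in only two ways. Either two distinct members of $\mathcal P$ agree at its point, or $E_t=E_{t'}$ at one of its ends for the time $t'\ne t$ of some member. The total probability is therefore at most
$$14\delta+\big(|\mathcal P|^2+2|\mathcal P|\big)D/F\le15\delta.$$

Before the deletion there are $d|V|$ independent arcs, and the expected number of satisfied irregular ones is at most $15|V|/d$. By the Chernoff bound, this number exceeds $(C-4)|V|$ with probability at most $d^{-(C-4)|V|}$. There are $d^{O(c_2r^{11}|V|)}$ triples $(t,A,A')$. So for large $c_1$, with probability at least $0.9$, every triple has at most $(C-4)|V|$ satisfied irregular arcs.

Assume this event and the event of Claim 2, and let $(t,x)$, $A$ and $A'$ be as in (G3). If the type of a regular arc has time $t$, then it encodes $(t,x)$, and both labels are as required.

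Consider a type $g$ with time $t'\ne t$. Let $X_g$ and $X'_g$ be the sets of tails and heads of the regular arcs of this type. A label matched by $g$ has tag $h_v(t')$, and by assumption it has tag $h_v(t)$. So $X_g\cup X'_g\subseteq U_{t,t'}$. By Claim 2, there are at most $2(|X_g|+|X'_g|)$ regular arcs of type $g$. The sets $X_g$ are pairwise disjoint, and so are the sets $X'_g$. All such types together thus account for at most $4|V|$ arcs. With the irregular arcs, this gives at most $C|V|$ exceptions and proves (G3).

The three bad events have total probability at most $0.3$, which completes the proof of Lemma 4. ∎
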